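# Isentropes of Real Polynomial Maps Need Not Be Path Connected

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

Dawson, Galeeva, Milnor and Tresser [DGMT] conjectured that every locus of constant topological entropy, or *isentrope*, in the space of real cubic maps is connected. They deduced this from generic hyperbolicity. Connectedness has since been proved in every degree, and Bruin and van Strien have conjectured that isentropes are even contractible. We disprove that conjecture in every degree $d\ge3$, and we determine the topology of all but countably many cubic isentropes:

> *In each degree $d\ge 3$, and for either shape, there is a dense set of entropies in $[0,\log d]$ whose isentropes are neither path connected nor locally connected.*
>
> *In degree three, the isentrope of entropy $h$ is a simple arc whenever $e^h$ is not an algebraic integer.*

(See Theorems 1 and 2 in Sections 7 and 8.) For cubic maps, the levels at which the isentrope fails to be an arc therefore form a countable dense set.

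Section 2 fixes notation, and Section 3 describes the problem and earlier work. Section 4 constructs a supply of post-critically finite maps, called seeds. Section 5 finds small windows in parameter space near each seed. Section 6 derives a linear relation which holds along the isentrope through such a window, and Section 7 shows that no path in this isentrope can leave the window. Section 8, which is independent of Sections 4–7, treats the cubic arcs.

## 2. The Parameter Space and the Entropy Function.

Fix $b\ge2$ and a *shape*, that is, the direction of the first lap. Let $\mathcal P$ be the space of real polynomials $f$ of degree $b+1$ and of this shape which map $I=[0,1]$ into itself, map $\partial I$ into itself, and have $b$ distinct critical points $c_1<\dots<c_b$ in the interior of $I$. The critical values $v_i=f(c_i)$ identify $\mathcal P$ with a convex $b$-dimensional set [MTr, §3]. For $b=2$ this is the parameter triangle $\overline T$ of [DGMT] with the edge $v_1=v_2$ removed. The entropy vanishes on that edge.

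The entropy of a piecewise monotone map is $h(f)=\inf_N \frac1N\log\ell(f^N)$, where $\ell$ counts laps. It is continuous on $\mathcal P$ and on $\overline T$, and takes all values in $[0,\log(b+1)]$. We write
$$\mathcal I(h_0)=\{f\in\mathcal P: h(f)=h_0\}.$$

We need two standard facts. (Compare [P], [MTh], [dMvS].) First, if $h(f)=\log s>0$, there is a non-atomic probability measure $\mu_f$ with
$$\mu_f(f(J))=s\,\mu_f(J)\quad\text{for every interval $J$ contained in a lap.}\tag{1}$$
We choose one such measure for each $f$. No continuity in $f$ will be needed. Second, suppose that a finite invariant set contains the boundary and all turning points. Then $e^{h}$, if larger than $1$, is the spectral radius of the transition matrix of the complementary intervals.

## 3. The Contractibility Problem.

Milnor and Tresser [MTr], using a theorem of Heckman, proved that cubic isentropes are connected and in fact cellular. They asked whether isentropes are contractible. Bruin and van Strien [BvS2] proved connectedness in every degree, and Kozlovski [K] later gave a shorter proof by means of constant slope models. The following is proposed in [BvS2, §1.1], and is listed as open in [K].

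> **Contractibility Conjecture.** *Every isentrope $\mathcal I(h_0)\subset\mathcal P$ is contractible.*

The analogous statement is true for stunted sawtooth maps [DGMT], [MTr].

The closest earlier negative result is in [BvS1], which adapts an idea of Friedman and Tresser [FT]. For $b\ge4$ (their construction also covers $b=3$), there is a dense set of $h_0\in[0,\log(b-1)]$ for which $\mathcal I(h_0)$ contains a comb and is not locally connected. This leaves open the cubic case, the higher entropies, and path connectedness. That paper asks whether local connectivity can fail for $h_0>\log(b-1)$, or when $e^{h_0}$ is not algebraic. Theorem 1 answers the first question, and Theorem 2 answers the second for cubic maps.

The mechanism behind Theorem 1 is as follows. Take a map whose critical points all lie on one long periodic orbit. It belongs to a window in which this orbit survives as a cycle of intervals. To leave the window at constant entropy, one must destroy the cycle in a saddle-node bifurcation. The critical orbits then drift through the resulting gate, and two of them must escape at nearly the same time. Along a path leading back to the window, the phase at which they leave the gate takes every value. We show that the escape times cannot agree at every phase.

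Saddle-node bifurcations are also the source of the combs in [FT] and [BvS1]. The use of the phase to obstruct paths in a parameter space appears, for a different problem, in Hubbard and Schleicher [HS]. The linear structure of constant slope maps at fixed entropy is exploited in [K].

## 4. Seeds.

The *itinerary* of an orbit segment is the sequence of laps which it visits. All intervals are understood to be non-degenerate.

**Definition.** A $b$-modal interval map $f$ which carries the boundary into itself, with $h(f)=\log s>0$, is a *seed* if it has the following three properties.

- **(S1)** There is a periodic orbit $Y$ in the interior, containing no turning point, on which the orbit of every turning value lands without meeting a turning point.
- **(S2)** There is a compact neighborhood $V$ of the set of turning points such that, for every interval $J$, the interiors of the images $f^m(J)$ cover $V$.
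- **(S3)** For some $N$, the segments $x,f(x),\dots,f^{N-1}(x)$ which avoid the interior of $V$ have fewer than $s^N$ different itineraries.

These properties are invariant under topological conjugacy.

> **Lemma 1.** *The entropies of the seeds in $\mathcal P$ are dense in $[0,\log(b+1)]$.*

**Proof.** *A map of constant slope.* Choose $s\in(1,b+1)$ and a small $\theta>0$, algebraically independent over $\mathbb Q$. Let $\Delta(x)$ be the distance from $x$ to $2\mathbb Z$. According to the shape, let $q_0(x)$ be $\Delta(sx+\theta)$ or $1-\Delta(sx+\theta)$ on $[0,1]$. This map has $b_0=\lfloor s\rfloor\le b$ turning points, with values in $\{0,1\}$. The orbits of $0$ and $1$ are infinite, since they consist of polynomials in $s,\theta$ of unbounded degree.

There is a finite union $A$ of closed intervals, cyclically permuted by $q_0$ and containing the turning points in its interior, such that every subinterval of $A$ has an iterate equal to a component of $A$. For $s<2$ this is the familiar structure of a tent map [BB]. For $s>2$ take $A=[0,1]$: an interval containing at most one turning point grows by at least the factor $s/2$, and one containing two maps onto $[0,1]$. The convex hull $[a',a]$ of $A$ is invariant, and its endpoints are first or second images of turning points.

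Extend $q_0|_{[a',a]}$ to a continuous map $q$ of $\mathbb R$, affine with slope $\pm s$ on each side. Make no turn at $a'$, and turn at $a$ exactly when $b-b_0$ is odd. The points with bounded orbit form an interval $I_0$ whose boundary maps into itself. Since $a'$ and $a$ have infinite orbits, they are interior to $I_0$.

Let $\Sigma$ consist of $a$ and the turning points of $q_0$. No point of $\Sigma$ is preperiodic. By expansion, every interval in $I_0$ has an iterate with a point of $\Sigma$ in its interior, so its iterates cover each component of $A$. Choose a periodic orbit $Y\subset A$. Its iterated preimages are dense in $I_0$ and miss $\Sigma$.

*Inserting spikes.* Let $\varepsilon>0$ be small. For each $c\in\Sigma$ choose iterated preimages $u_c^-<q(c)<u_c^+$ of $Y$, interior to $I_0$ and within $\varepsilon$ of $q(c)$. Their forward orbits form a finite set disjoint from $\Sigma$. Choose a closed interval $Z_c$ centered at $c$ which misses this finite set and satisfies $q(Z_c)\subset(u_c^-,u_c^+)$.

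Over $Z_c$, replace the graph of $q$ by a polygonal line with the same endpoints and the same initial and final directions, whose maxima equal $u_c^+$ and whose minima equal $u_c^-$. Use one turning point, placed at $c$, if $c\ne a$. Use $b-b_0$ turning points if $c=a$. The result is a $b$-modal map $g$ of $I_0$, of the required shape, with $|g-q|\le2\varepsilon$. If the $Z_c$ are short enough, then $|g'|\ge s$. Property (S1) is clear. Put $V=\bigcup Z_c$.

*Property (S2).* Fix $y\in Y$ and two short intervals $J^\pm$ adjacent to $y$, independent of $\varepsilon$. Every interval has a $g$-iterate containing a turning point. Hence it has one containing a one-sided neighborhood of $y$, and hence one containing $J^+$ or $J^-$.

Each turning point $c$ of $q_0$ is interior to some $q$-iterate of $J^\pm$. For small $\varepsilon$, the corresponding $g$-iterate contains a fixed neighborhood of $c$, with $Z_c$ in its interior. Finally, $a=q^j(c)$ for one such $c$ and some $j\le2$. Because of the spike, $g^j(c)$ lies to the right of $a$, and it is outside $Z_a$. So the $g^j$-image of the fixed neighborhood of $c$ contains $Z_a$ in its interior.

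*Property (S3).* Let $2\eta$ be the least radius of the $Z_c$. Let $E_N\subset I_0$ be the set of points whose first $N$ iterates under $q$ stay at distance at least $\eta$ from $\Sigma$. The set $E_\infty=\bigcap E_N$ is closed, invariant and nowhere dense. If $x\in E_\infty$, then $q^N$ maps the interval of radius $\eta s^{-N}$ about $x$ affinely onto an interval of radius $\eta$. In the latter interval the proportion of $E_\infty$ is bounded away from $1$. Thus $E_\infty$ has no density points, and $|E_N|\to0$.

A $g$-orbit segment of length $N$ which avoids the interior of $V$ is a $q$-orbit segment. Its initial point lies in a subinterval of $E_N$, of length $\eta s^{-N}$, all of whose points visit the same components of $I_0\setminus\Sigma$. So there are at most $s^N|E_N|/\eta=o(s^N)$ such itineraries. Since $|g'|\ge s$ gives $h(g)\ge\log s$, this proves (S3).

*The entropy of $g$.* The set $\Sigma_N=\bigcup_{j<N}q^{-j}(\Sigma)$ has at most $s^{N+o(N)}$ points. For fixed $N$ and small $\varepsilon$, the turning points of $g^N$ lie near $\Sigma_N$. No point of $\Sigma$ is periodic, so near each point of $\Sigma_N$ at most $\#\Sigma$ of the $N$ factors of $g^N$ fail to be monotone. Hence
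$$\ell(g^N)\le1+(b+1)^{\#\Sigma}\,\#\Sigma_N,$$
and so $h(g)\to\log s$ as $\varepsilon\to0$.

Finally, Thurston's theorem for real polynomials says that a post-critically finite, piecewise linear, expanding map such as $g$ is topologically conjugate to a map in $\mathcal P$. (See [MTr, Appendix B], [BMS].) ∎

> **Lemma 2.** *Let $f_*\in\mathcal P$ be a seed, and let $\theta>0$. Then $\mu_f(J)$ is bounded away from zero, for all $f$ sufficiently near $f_*$ and all intervals $J$ of length at least $\theta$.*

**Proof.** Otherwise there are maps $f_m\to f_*$ and a fixed interval $J$ with $\mu_{f_m}(J)\to0$. By (S2) and compactness, a bounded number of $f_m$-iterates of $J$ cover a fixed neighborhood $V'$ of $V$. By (1), the measure of $V'$ tends to zero. So does the measure of the set of points which enter $V'$ before time $N$, where $N$ is as in (S3).

For large $m$, every remaining point has one of the itineraries counted in (S3). The points with a given itinerary have measure at most $e^{-Nh(f_m)}$. Hence the total mass is eventually less than $1$, which is absurd. ∎

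## 5. Windows in Parameter Space.

Fix a seed $f_*\in\mathcal P$ with $h(f_*)<\log(b+1)$. It is post-critically finite with no periodic critical point, so all of its cycles are repelling. Choose $y\in Y$, of period $\tau$, and integers $N_i$ with $f_*^{N_i}(c_i)=y$. For $f$ near $f_*$ we keep the symbols $c_i,v_i,y$ for the continuations. We write the multiplier of $y$ as $\pm e^{\tau\chi}$, where $\chi=\chi(f)>0$.

The critical points of $f_*$ are simple, and land on a repelling cycle without meeting a critical point. In this situation the transversality theorem ([FG, §4], [LSS]) asserts that
$$f\mapsto\big(f^{N_i}(c_i)-y\big)_{1\le i\le b}\tag{2}$$
is a local diffeomorphism at $f_*$. We work in a small closed ball $\mathcal N$ about $f_*$ on which it is a diffeomorphism. From now on, the indices of $c_i$ and of the objects attached to it are read modulo $b$.

Let $\Omega$ be a small interval about $y$ on which $f^\tau$ is linearizable. Let $\psi:\Omega\to\Omega$ be the inverse branch of $f^\tau$ which fixes $y$. By (S2) there are points $y_i$ interior to $\Omega$ with $f_*^{N_i'}(y_i)=c_{i+1}$. By (S1) no earlier point of this orbit is critical, so $y_i$ also has a continuation.

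Choose positive numbers $\omega_1,\dots,\omega_b$, *linearly independent over $\mathbb Q$*, with sum $1$. For a large integer $k$ put
$$n_i=N_i+\tau\lfloor k\omega_i\rfloor+N_i',\qquad n=n_1+\dots+n_b.$$
Thus $n_i/n\to\omega_i$ as $k\to\infty$. Define $m_l$ for all integers $l$ by $m_0=0$ and $m_{l+1}=m_l+n_l$. In what follows $k$ is always large, and the constants in $O(\cdot)$ and $\asymp$ do not depend on $k$ or $f$.

Fix a small $\eta>0$, shrink $\mathcal N$ accordingly, and put $U_i=[c_i-\eta,c_i+\eta]$. Pull $U_{i+1}$ back to a neighborhood of $y_i$, then by $\psi^{\lfloor k\omega_i\rfloor}$, and then by the branch of $f^{-(N_i-1)}$ which sends $y$ close to $v_i$. This gives an interval $B_i$ and a diffeomorphism
$$F_i=f^{n_i-1}:B_i\to U_{i+1}.$$
Neither $B_i$ nor its intermediate images meet any $U_l$. The inverse of $F_i$ extends univalently to the complex disk of radius $2\eta$ about $c_{i+1}$. By linearization and the Koebe theorem,
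$$|F_i'|\asymp e^{\chi n_i},\qquad |x-y|=O(e^{-\chi n_i})\quad\text{for }x\in f^{N_i-1}(B_i).\tag{3}$$

Suppose that $v_i\in B_i$ for every $i$. Then $U_i'=U_i\cap f^{-1}(B_i)$ is an interval about $c_i$, and
$$Q_i=f^{n_i}:U_i'\to U_{i+1}$$
is unimodal. A point $x_l\in U_l$ is said to be at *stage* $l$. Its orbit continues with $x_{l+1}=Q_l(x_l)$ as long as $x_l\in U_l'$. It *escapes* at stage $l$ if $x_l\in U_l\setminus U_l'$. For $0\le i<b$, let $x^i_l$ be the orbit which starts with $x^i_i=c_i$.

**Definition.** The *window* $W_k$ is the set of $f\in\mathcal N$ such that $v_i\in B_i$ for all $i$ and none of these $b$ critical orbits escapes. It is compact.

We next rescale. Put $A_i=\frac12Q_i''(c_i)$, so that $|A_i|\asymp e^{\chi n_i}$. There are unique non-zero real numbers $r_i$, periodic in $i$, with $r_{i+1}=A_ir_i^2$. The quantities $L_i=-\log|r_i|$ satisfy
$$2L_i=L_{i+1}+\chi n_i+O(1),\qquad \frac2\chi L_i=\sum_{j\ge0}2^{-j}n_{i+j}+O(1).\tag{4}$$
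Use the coordinate $\xi=(x-c_i)/r_i$ on $U_i$. Let $\tilde Q_i$ be the map $Q_i$ in these coordinates, let $a_i=\tilde Q_i(0)$, and let $\xi^i_l$ be the coordinate of $x^i_l$.

By bounded distortion, $\tilde Q_i(\xi)-a_i\asymp\xi^2$ on the whole domain. Hence there is a constant $C_0$ such that
$$\tilde Q_i(\xi)\ge2|\xi|\quad\text{whenever}\quad|\xi|\ge\max(C_0,|a_i|).\tag{5}$$
Let $\mathcal W_k$ be the open set of $f\in\mathcal N$ with $v_i\in B_i$ and $|a_i|<C_0$ for all $i$.

> **Lemma 3.** *The set $\mathcal W_k$ contains $W_k$, and shrinks to $f_*$ as $k\to\infty$. The window contains a map $f_k$ with $Q_i(c_i)=c_{i+1}$ for all $i$. Uniformly for $f\in\mathcal W_k$:*
>
> *(a) $\tilde Q_i(\xi)-\xi^2-a_i\to0$ on compact subsets of $\mathbb C$ as $k\to\infty$;*
>
> *(b) every orbit which reaches $|\xi|\ge C_0$ escapes;*
>
> *(c) if $x\in U_l\setminus U_l'$, then $e^{-\chi n_l}=O(|x-c_l|^2)$ and $\log|\xi|\asymp n$.*

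**Proof.** If the largest of the $|a_i|$ is at least $C_0$, then the corresponding critical orbit escapes by (5). This gives $W_k\subset\mathcal W_k$, and (b) also follows from (5). The set $\mathcal W_k$ shrinks to $f_*$ by (2) and (3).

The equations for $f_k$ read $f^{N_i}(c_i)-y=\psi^{\lfloor k\omega_i\rfloor}(y_i)-y$. Their right sides tend to zero uniformly on $\mathcal N$. So they have a solution, by (2) and the Brouwer fixed point theorem.

For bounded $\xi$, both $x-c_i$ and $Q_i(x)-c_{i+1}$ tend to zero, so the distortion tends to $1$. This proves (a). The endpoints of $U_l'$ map to an endpoint of $U_{l+1}$, so their distance from $c_l$ is $\asymp e^{-\chi n_l/2}$. By (4), a point of $U_l\setminus U_l'$ therefore has $\frac12L_{l+1}-O(1)\le\log|\xi|\le L_l$. This proves (c). ∎

## 6. The Balance between Critical Orbits.

Throughout this section, $f\in\mathcal W_k$ and $h(f)=h(f_k)=\log s$. Put $H(x)=\mu_f([0,x])$, and define a second coordinate on $U_i$ by
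$$\hat x=\operatorname{sgn}(r_i)\,\big(H(x)-H(c_i)\big).$$
It is a non-decreasing function of $\xi$. By (1), orbits satisfy
$$\hat x_{l+1}=s^{n_l}\big(|\hat x_l|+d_l\big),\qquad\text{where}\quad d_l=s^{-n_l}\,\widehat{Q_l(c_l)}.\tag{6}$$

> **Lemma 4.** *If $x\in U_l\setminus U_l'$, then $|\hat x|\asymp|x-c_l|^{2(\log s)/\chi}$.*

**Proof.** Put $\varrho=|x-c_l|^2$. The map $f^{N_l}$ carries the interval between $c_l$ and $x$ monotonically onto an interval in $\Omega$ of length $\asymp\varrho$. By (3) and Lemma 3(c), this image lies within $O(\varrho)$ of $y$.

Apply $f^\tau$ until the image is about to leave $\Omega$. This takes $t$ iterations of $f$, where $e^{\chi t}\asymp1/\varrho$, and produces an interval of length $\asymp1$. By Lemma 2 that interval has measure $\asymp1$. Hence $|\hat x|\asymp s^{-t}\asymp\varrho^{(\log s)/\chi}$. ∎

> **Lemma 5.** *There are numbers $\alpha_i\asymp1$ with $\sum_{i=1}^b\alpha_id_i=0$.*

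**Proof.** Let $\Pi$ consist of $\partial I$ and the critical cycle of $f_k$. Let $\mathbf M$ be the transition matrix of $f_k$ on the intervals into which $\Pi$ cuts $I$. Choose a non-negative row vector $\rho\ne0$ with $\rho\mathbf M=s\rho$. Let $J_i^-$ and $J_i^+$ be the intervals to the left and right of $c_i$, and put $\alpha_i=\rho(J_i^-)+\rho(J_i^+)$.

If $f_k^m(J)\supset J'$, then $\rho(J')\ge s^{-m}\rho(J)$. Every interval of the partition has an endpoint on the cycle, so some iterate of it contains one of the $J_i^\pm$. Thus the $\alpha_i$ are not all zero. Each $J_i^\pm$ contains half of $U_i$. By (S2), it therefore has an iterate of bounded order with any given $c_j$ in its interior. So the $\alpha_i$ are mutually comparable, and we may normalize $\rho$ so that $\alpha_i\asymp1$.

Now consider $f$, and put $z_i=F_i^{-1}(c_{i+1})$. Each $p\in\Pi$ has a counterpart $p^*$ for $f$: a boundary point, a critical point, or one of the points $f^j(z_i)$ with $0\le j\le n_i-2$. These points depend continuously on $f\in\mathcal N$, so $p^*$ lies in the same lap as $p$. The defect
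$$e(p)=H(f(p^*))-H\big((f_k(p))^*\big)$$
is zero except at the critical points, where $e(c_i)=H(v_i)-H(z_i)$.

For an interval $J=[p,p']$ of the partition, put $\lambda(J)=H(p'^*)-H(p^*)$. Let $\epsilon(J)=\pm1$ be the direction of $f_k$ on $J$. Then (1) and a telescoping sum give
$$s\lambda(J)-(\mathbf M\lambda)(J)=\epsilon(J)\big(e(p')-e(p)\big).$$
Multiply by $\rho(J)$ and sum over $J$. The left side vanishes. Since $\epsilon(J_i^+)=-\epsilon(J_i^-)=\operatorname{sgn}f''(c_i)$, we obtain
$$\sum_i\alpha_i\operatorname{sgn}f''(c_i)\,e(c_i)=0.$$
Finally, $\operatorname{sgn}r_{i+1}=\operatorname{sgn}F_i'\cdot\operatorname{sgn}f''(c_i)$, so $d_i=s^{-1}\operatorname{sgn}f''(c_i)\,e(c_i)$. ∎

> **Lemma 6.** *Suppose that $f\notin W_k$, and put $\delta=\max|d_i|$. Then $\delta>0$, and every critical orbit satisfies $|\hat x^i_l|=O(\delta s^{m_l-m_i})$. There are two distinct indices $i^+$ and $i^-$ whose orbits satisfy*
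> $$|\hat x^i_l|\asymp\delta s^{m_l-m_i}\qquad(l>i),$$
> *with $\hat x^i_l>0$ in the case $i=i^+$. Both of these orbits escape. If $i=i^\pm$ and the escape occurs at stage $l$, then*
> $$\log_s\frac1\delta=m_l-m_i+\sum_{j\ge0}2^{-j}n_{l+j}-\frac2\chi\log|\xi^i_l|+O(1).\tag{7}$$

**Proof.** If $\delta=0$, then $\hat x=0$ along every critical orbit. By Lemma 4 none of them escapes, so $f\in W_k$. Hence $\delta>0$. By Lemma 5 there are indices with $d_{i^+}\asymp\delta$ and $-d_{i^-}\asymp\delta$.

For any $i$, put $u_l=s^{-(m_l-m_i)}\hat x^i_l$. Then (6) becomes
$$u_{i+1}=d_i,\qquad u_{l+1}=|u_l|+s^{-(m_l-m_i)}d_l.$$
All of the $n_l$ tend to infinity with $k$. So $u_l=|d_i|+o(\delta)$, uniformly for $l\ge i+2$. This gives the stated bounds and the positivity. The two orbits escape because $|\hat x|\le1$.

At the stage of escape, Lemma 4 gives $\log_s|\hat x^i_l|=\frac2\chi(\log|\xi^i_l|-L_l)+O(1)$. Together with (4), this yields (7). ∎

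## 7. The Gate, and the Contractibility Conjecture.

We use the real case of the basic theorem on parabolic implosion. (See [La], [Do], [Shi].)

> **Lavaurs' Theorem.** *Let $R$ be a real polynomial with $R'>0$ and $R''>0$ on $(0,\infty)$, and with a fixed point $p>0$ of multiplier $1$. There are increasing real analytic maps $\Phi:(0,p)\to\mathbb R$ and $\Psi:\mathbb R\to(p,\infty)$, the Fatou coordinates, with $\Psi$ onto and*
> $$\Phi(R(\xi))=\Phi(\xi)+1,\qquad\Psi(u+1)=R(\Psi(u)).$$
> *Suppose that real holomorphic maps $R_k$ converge to $R$ on compact sets, and that $\xi_k\to\xi$ and $\xi_k'\to\xi'$ in $(0,p)$. If $R_k^{M_k}(\xi_k)\to\Psi(\Phi(\xi)+\sigma)$, then $R_k^{M_k}(\xi_k')\to\Psi(\Phi(\xi')+\sigma)$.*

Write $\mathcal I_k=\mathcal I(h(f_k))$.

> **Lemma 7.** *For all sufficiently large $k$ the following holds. If a connected set $K\subset\mathcal I_k\cap\mathcal W_k$ meets $W_k$, and if each $a_i$ varies by less than $1/k$ on $K$, then $K\subset W_k$.*

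**Proof.** Suppose that there are counterexamples $K_k$ for infinitely many $k$, and choose $g_k\in K_k\setminus W_k$. Write $n=\nu_k2^{bj_k}$, with $j_k$ an integer and $1\le\nu_k<2^b$. After passing to a subsequence, we may assume three things:

- $\nu_k$ converges to a limit $\nu$;
- each $a_i$ converges, uniformly on $K_k$, to a constant $a_i^\infty$;
- the index $i^+$ of Lemma 6 is the same for all $g_k$.

Relabel the stages cyclically so that this index is $0$. By Lemma 3(a), the maps $\tilde Q_i$ converge, uniformly over $K_k$, to $P_i(\xi)=\xi^2+a_i^\infty$. Put
$$\tilde R=\tilde Q_{b-1}\circ\dots\circ\tilde Q_0,\qquad R=P_{b-1}\circ\dots\circ P_0.$$
Since $K_k$ meets $W_k$, Lemma 3(b) shows that the critical orbits of the limiting system are bounded.

*Step 1. The limit is parabolic.* For $g_k$, the orbit $\xi^0_l$ is positive for $l>0$, and it escapes. Hence $\tilde R$ is increasing on any fixed interval $[0,C]$ once $k$ is large. Moreover $\tilde R(\xi)>\xi$ there, since otherwise $[0,\xi]$ would trap this orbit.

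In the limit, the successive images of $0$ under $P_0,\dots,P_{b-1}$ are non-negative, so $R'>0$ and $R''>0$ on $(0,\infty)$. Also $R(\xi)\ge\xi$ for $\xi\ge0$. As $R'(0)=0$, this forces $R(0)>0$. The bounded increasing orbit of $0$ converges to a fixed point $p>0$, and necessarily $R'(p)=1$. By strict convexity, all points beyond $p$ tend to infinity.

Let $\zeta_i=\lim_k\xi^i_{2b}$. Since $R$ is even, $\zeta_i\ge R(0)>0$. By boundedness, $\zeta_i\le p$. We claim that $\zeta_i<p$. Otherwise, since $R^3(0)<p$, the map $g_k$ would satisfy $\xi^i_{2b}>\xi^0_{3b}$ for large $k$. This would give $\hat x^i_{2b}\ge\hat x^0_{3b}$. But by Lemma 6 the left side is $O(\delta s^{2n})$, while the right side is $\asymp\delta s^{3n}$. This proves the claim, and we put $t_i=\Phi(\zeta_i)$.

*Step 2. Every phase occurs.* Fix $\sigma\in\mathbb R$ and put $\zeta=\Psi(\sigma+t_0)>p$. For large $k$ and $f\in K_k$, an orbit with $\xi\ge\zeta$ at a stage divisible by $b$ goes on to pass $C_0$, and escapes. So for $f\in K_k\cap W_k$ we have $\xi^0_{Mb}<\zeta$ for all $M$. For $g_k$, on the other hand, $\xi^0_{M_0b}>\zeta$ for some $M_0$.

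Consider the finite sequence $\xi^0_{Mb}$ with $M\le M_0$. The maps in $K_k$ for which it stays below $\zeta$ form a relatively open set. So do the maps for which its first term $\ge\zeta$ exists and is strictly larger than $\zeta$. These two sets are disjoint, the first is non-empty, and $g_k$ is not in the first. Since $K_k$ is connected, they do not cover it. So there are a map $f\in K_k$ and an integer $M$ with $\xi^0_{Mb}=\zeta$.

This map is not in $W_k$. For the maps chosen in this way, Lavaurs' Theorem gives
$$\xi^i_{Mb}\to\Psi(\sigma+t_i)\qquad\text{for every }i.$$

*Step 3. The times of escape.* Let
$$\Gamma(\xi)=\lim_{l\to\infty}2^{-l}\log|P_{l-1}\circ\dots\circ P_0(\xi)|$$
be the Green function of $R$. It is positive and real analytic on $(p,\infty)$, and tends to $0$ at $p$. Thus $G_i(\sigma)=\Gamma(\Psi(\sigma+t_i))$ is positive and real analytic on $\mathbb R$, and tends to $0$ as $\sigma\to-\infty$.

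For large $|\xi|$ we have $\log\tilde Q_l(\xi)=2\log|\xi|+O(1)$ on the whole domain. So $2^{-l}\log\xi^i_{Mb+l}$ changes by only $O(2^{-l_0})$ after a large fixed step $l_0$. At step $l_0$ it converges as $k\to\infty$. Hence, for the maps of Step 2,
$$2^{-l}\log\xi^i_{Mb+l}\to G_i(\sigma)\qquad\text{as }k,l\to\infty,$$
up to and including the stage of escape.

Let $i$ be one of the two indices which Lemma 6 provides for these maps, and let its orbit escape at stage $Mb+l$. Then $l\to\infty$, and Lemma 3(c) gives $2^l\asymp n$, with constants now depending on $\sigma$. So $l=bj_k+\lambda$ with $\lambda$ bounded. Pass to a further subsequence along which both indices, and both values of $\lambda$, are constant. Put
$$\bar m_\lambda=\lim\frac{m_\lambda}n,\qquad S_\lambda=\sum_{j\ge0}2^{-j}\omega_{\lambda+j},\qquad \kappa=\frac2{\nu\,\chi(f_*)}.$$
Dividing (7) by $n$, we find that
$$\frac1n\log_s\frac1\delta-M-j_k\ \longrightarrow\ \bar m_\lambda-\bar m_i+S_\lambda-\kappa\,2^\lambda G_i(\sigma).$$
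The left side is the same for the two indices. So for every $\sigma$ there are integers $\lambda,\lambda'$ and distinct $i,i'\in\{0,\dots,b-1\}$ with
$$\bar m_\lambda-\bar m_i+S_\lambda-\kappa\,2^\lambda G_i(\sigma)=\bar m_{\lambda'}-\bar m_{i'}+S_{\lambda'}-\kappa\,2^{\lambda'}G_{i'}(\sigma).\tag{8}$$

*Step 4. The contradiction.* There are only countably many quadruples $(\lambda,\lambda',i,i')$, so one of them satisfies (8) for uncountably many $\sigma$. By analyticity it satisfies (8) for all $\sigma$. Letting $\sigma\to-\infty$, we obtain
$$S_\lambda-S_{\lambda'}=\bar m_{\lambda'}-\bar m_\lambda+\bar m_i-\bar m_{i'}.\tag{9}$$

Suppose that $\lambda\equiv\lambda'$ modulo $b$. Then the left side is zero and $\bar m_{\lambda'}-\bar m_\lambda$ is an integer. This is impossible, since $0<|\bar m_i-\bar m_{i'}|<1$.

Otherwise $\lambda-\lambda'\equiv j$ modulo $b$, with $0<j<b$. The right side of (9) is an integer combination of $\omega_1,\dots,\omega_b$. The left side is a rational combination in which $\omega_\lambda$ has coefficient
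$$\frac{1-2^{-j}}{1-2^{-b}}\in(0,1).$$
This contradicts the independence of the $\omega_i$. ∎

> **Theorem 1.** *For every $b\ge2$ and either shape, there is a dense set of $h_0\in[0,\log(b+1)]$ for which the isentrope $\mathcal I(h_0)$ is neither path connected nor locally connected. In particular, the Contractibility Conjecture is false in every degree at least three.*

**Proof.** Since $h(f_k)\to h(f_*)$, it suffices by Lemma 1 to treat $\mathcal I_k$ for large $k$.

First, $\mathcal I_k$ is not contained in $W_k$. Indeed, since $b\ge2$, there is a path in $\mathcal P\setminus\{f_*\}$ from a map of entropy less than $h(f_*)$ to a map of entropy greater than $h(f_*)$. For large $k$ this path misses $W_k$ and meets $\mathcal I_k$.

By Lemma 7, each point of $W_k$ has a neighborhood in which every connected subset of $\mathcal I_k$ that meets $W_k$ lies in $W_k$. So for any path $\gamma$ in $\mathcal I_k$, the closed set $\gamma^{-1}(W_k)$ is also open. The path component of $f_k$ therefore lies in $W_k$, and is not all of $\mathcal I_k$.

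Similarly, if $\mathcal I_k$ were locally connected, then $\mathcal I_k\cap W_k$ would be open and closed in it. This is impossible, since $\mathcal I_k$ is connected [BvS2]. ∎

**Remark.** The obstruction to paths lies in the interior of $\mathcal P$. So these isentropes still fail to be path connected if one adds maps with degenerate or non-real critical points to the parameter space.

## 8. Cubic Isentropes which are Arcs.

Now let $b=2$, with either shape. Call $h_0$ *generic* if $e^{h_0}$ is not an algebraic integer. All but countably many values are generic.

We recall the stunted sawtooth model. (See [DGMT, §4], [MTr, §5].) Let $S$ be the sawtooth map with slopes $\pm3$. Given $f\in\mathcal P$, let $w_i(f)$ be the point whose $S$-itinerary agrees with the $f$-itinerary of $v_i$, up to and including the first visit to a critical point. The vector $w=(w_1,w_2)$ is equivalent to the kneading data of $f$. The map $S_w$, obtained by truncating $S$ at the heights $w_i$, has the same entropy as $f$. This entropy is monotone in each $w_i$ separately.

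The number $w_i(f)$ is rational whenever the orbit of $v_i$ meets a critical point or converges to a cycle. If both $w_i$ are rational, then $S_w$ has a finite Markov partition, so its entropy is not generic.

We also need the following. (See [KSS], with [CvS] for parabolic cycles and [She] for line fields. Compare [BvS2, §3].)

> **Rigidity Theorem.** *If two maps in $\mathcal P$ are topologically conjugate on $\mathbb R$, by a conjugacy which matches parabolic cycles, then they are quasiconformally conjugate on $\mathbb C$. The Julia set of a map in $\mathcal P$ carries no invariant line field.*

> **Lemma 8.** *Let $f,g\in\mathcal P$ have the same generic entropy.*
>
> *(a) At most one $w_i(f)$ is rational. The map $f$ has at most one non-repelling real cycle, and only one critical orbit converges to it.*
>
> *(b) If $w_i(f)=w_i(g)$ is rational for some $i$, then $f$ and $g$ have the same kneading data.*
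>
> *(c) Suppose that $f$ and $g$ have the same kneading data. If neither has a non-repelling real cycle, or if both have one with the same period and multiplier, then $f=g$.*

**Proof.** Part (a) follows from the remarks above, since each attracting or parabolic cycle has a critical point in its immediate basin.

In (b), suppose that the other coordinates differ. By monotonicity, the entropy is constant on the segment from $w(f)$ to $w(g)$. This segment contains a rational point, which is impossible.

For (c), note that a non-repelling cycle cannot lie in $\partial I$, since it would then attract both critical values. Its immediate basin contains a single simple critical point. So the return map of this basin is determined, up to conformal conjugacy, by the multiplier. There are no wandering intervals, so $f$ and $g$ are topologically conjugate on $\mathbb R$ [dMvS, §II.3], and hence quasiconformally conjugate.

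Both Julia sets are connected, and the immediate basins are conformally conjugate. So the conjugacy can be taken conformal on the Fatou set. As there is no invariant line field, it is affine. It preserves $I$ and its orientation, so it is the identity. ∎

It follows that a generic isentrope meets each of the following sets in finitely many points.

1. *The maps with a cycle of given period $p$ and given multiplier in $[-1,1]$.* The critical point $c_i$ in the immediate basin has an itinerary of period dividing $2p$. So $w_i$ has finitely many possible values, all rational, and Lemma 8 applies.
2. *The maps with $f^m(c_i)=c_j$, for given $m\ge1$, $i$ and $j$.* If $i=j$, this reduces to the first case. If $i\ne j$, then $w_i$ has finitely many possible values, all rational. There is no non-repelling cycle, since the orbit of $c_j$ would converge to it.
3. *The boundary of $\overline T$.* Here some $w_i$ is $0$ or $1$. There is no non-repelling cycle, since it would attract the other critical point.

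> **Lemma 9.** *Let $K$ be a non-degenerate continuum in a generic isentrope $\mathcal I$. There is a continuous semialgebraic function $\phi$ on $\mathcal P$ which takes both signs on $K$ and has only finitely many zeros in $\mathcal I$. Each zero in $K$ has a neighborhood in which no two zeros of $\phi$ have the same generic entropy.*

**Proof.** Suppose first that some map in $K$ has an attracting cycle, of period $p$. Let $\Lambda(f)$ be the minimum of $1$ and the numbers $|(f^p)'(x)|$, where $x\in I$ and $f^p(x)=x$. This function is continuous. By case 1 above, it takes each value below $1$ only finitely often on $\mathcal I$. So it is not constant on $K$, and we can take $\phi=\Lambda-\lambda$ for a suitable $\lambda\in(0,1)$.

A zero $g\in K$ has one attracting cycle, and its other real cycles are repelling. For nearby zeros, the continuation of this cycle has the same multiplier, and the attracted critical point has the same itinerary. So Lemma 8 gives the last assertion.

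Now suppose that no map in $K$ has an attracting cycle. By cases 1 and 2, all but countably many maps in $K$ have no parabolic cycle and satisfy no relation $f^m(c_i)=c_j$. Any two of these have different kneading data, by Lemma 8(c). Hence some function $\phi(f)=f^m(c_i)-c_j$ takes both signs on $K$.

A zero $g\in K$ has no periodic critical point. So $j\ne i$, and the orbit of $v_i$ meets no critical point before it reaches $c_j$. Nearby zeros therefore have the same rational $w_i$. Those of generic entropy have no non-repelling cycle, and Lemma 8 applies again. ∎

> **Theorem 2.** *If $0<h_0<\log3$ and $e^{h_0}$ is not an algebraic integer, then the cubic isentrope $\mathcal I(h_0)$ is a simple arc with both endpoints on the boundary of $\overline T$.*

**Proof.** The set $\mathcal I=\mathcal I(h_0)$ is compact, and it is connected by [MTr]. Suppose that it is not locally connected. Then it contains pairwise disjoint continua $K_m$ which converge to a non-degenerate continuum $K$ [N, Chapter V]. The function $\phi$ of Lemma 9 takes both signs on $K_m$ for large $m$. So it has infinitely many zeros in $\mathcal I$, a contradiction. Thus $\mathcal I$ is locally connected, and hence arcwise connected.

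Two edges of $\overline T$ join the edge $v_1=v_2$, where $h=0$, to the opposite corner, where $h=\log3$. Each of them meets $\mathcal I$. Let $\gamma\subset\mathcal I$ be an arc from one of them to the other. It separates that corner from the edge $v_1=v_2$.

The function $h$ has connected fibers on the compact space $\overline T$. So the sets $\{h<h_0\}$ and $\{h>h_0\}$ are connected. They therefore lie in different components of $\overline T\setminus\gamma$.

Suppose that $\mathcal I\ne\gamma$. Then $\mathcal I$ contains an arc $K$ disjoint from $\gamma$. By case 3 above, we may take $K$ disjoint from $\partial\overline T$ as well. Let $g\in K$ be a point where the function $\phi$ of Lemma 9 changes sign along $K$. On a small disk about $g$ which misses $\gamma$, the function $h-h_0$ does not take both signs.

The zero set of $\phi$ is semialgebraic, and it separates every small disk about $g$. So it contains two short arcs which start at $g$ and are otherwise disjoint. The entropy is constant on neither arc, since $\phi$ has only finitely many zeros in $\mathcal I$. Both arcs therefore take all values in some interval on the same side of $h_0$. In particular they share a generic value, which contradicts Lemma 9. Hence $\mathcal I=\gamma$. ∎

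**Remark.** The proof of Theorem 2 uses the topology of the plane. For $b\ge3$, we do not know whether $\mathcal I(h_0)$ is contractible whenever $e^{h_0}$ is not an algebraic integer.
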